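# Boundary unique continuation for the Neumann problem below $C^{1,1}$, and its failure in $C^1$ and convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, the doubling inequality and strong unique continuation at the boundary for the Neumann problem in $C^{1,\alpha}$ domains. In $C^1$ domains we prove uniqueness from boundary sets of positive measure, and the sharp bound $C\sqrt\lambda$ for nodal sets of Neumann eigenfunctions. We also show that strong unique continuation at the boundary is false in $C^1$ domains of $\mathbb R^3$, for both the Dirichlet and the Neumann condition, and false for the Neumann condition in convex domains of $\mathbb R^5$.

## 1. Introduction

Let $L=\operatorname{div}(A\nabla)$, with $A$ symmetric, uniformly elliptic and Lipschitz on $\mathbb R^n$, and let $\partial_\nu u=\nu\cdot A\nabla u$. Solutions are real, weak, and locally $H^1$ up to the relevant part of $\partial\Omega$. Put
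$$I(x,r)=\int_{\Omega\cap B(x,r)}u^2 .$$
We say that $u$ *vanishes to infinite order* at $x$ if $I(x,r)=O(r^N)$ for every $N$.

### Previous results

For the Dirichlet condition, doubling and finite vanishing order at the boundary are known in convex domains [AEK] and in $C^{1,\mathrm{Dini}}$ domains [AE, KN]. In Lipschitz domains with small constant, Tolsa [T] proved uniqueness from sets of positive measure, and Logunov, Malinnikova, Nadirashvili and Nazarov [LMNN] proved the sharp nodal bound; see also [ZZ]. Whether doubling holds at every boundary point of a Lipschitz domain was open [CZZ, §1.1].

For the Neumann condition, Adolfsson and Escauriaza [AE] proved doubling and uniqueness from sets of positive measure in $C^{1,1}$ domains. Their reflection argument needs that regularity. The sharp nodal bounds [F, CY, LTY] also assume $C^{1,1}$. Special geometries such as cones are treated in [DFV]. Cai, Zhu and Zhuge [CZZ] proved doubling in *planar* $C^{1,\alpha}$ and convex domains, using the stream function, and raised the problem in higher dimensions.

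### New results

The $C^{1,\alpha}$ doubling theorem of [CZZ] holds in all dimensions, and the convex one does not.

**Theorem 1.** Let $\Omega\subset\mathbb R^n$ be a bounded $C^1$ domain whose normal has a modulus of continuity $\omega$ with $\int_0^1\omega(t)^{1/3}\,dt/t<\infty$. This includes every $C^{1,\alpha}$ domain, $\alpha>0$. Given $\Lambda\ge0$, there are $R_0,\theta,C>0$, depending on $\Omega,A,\Lambda$, with the following property. If $x\in\partial\Omega$, $R\le R_0$, and $u\not\equiv0$ satisfies
$$|Lu|\le\Lambda(|u|+|\nabla u|)\ \text{ in }\Omega\cap B(x,R),\qquad |\partial_\nu u|\le\Lambda|u|\ \text{ on }\partial\Omega\cap B(x,R),$$
then
$$I(x,2\rho)\le C\Big(\frac{I(x,R)}{I(x,\theta R)}\Big)^{C}I(x,\rho)\qquad(0<\rho\le\theta R).$$
In particular, $u$ has finite vanishing order at $x$.

A domain has *local Lipschitz constant at most $\varepsilon$* if near each boundary point it is, after a rotation, the region above an $\varepsilon$-Lipschitz graph. A $C^1$ domain has this property for every $\varepsilon>0$.

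**Theorem 2.** There are $c=c(n)>0$ and $\varepsilon>0$, the latter depending only on $n$ and ellipticity, such that the following holds. Let $\Omega$ have local Lipschitz constant at most $\varepsilon$. Let $u$ be a nonconstant solution of $Lu=0$ with $\partial_\nu u=0$ on a relatively open set $\Sigma\subset\partial\Omega$. Then:

1. The tangential gradient of $u$ is nonzero almost everywhere on $\Sigma$.
2. Every level set of $u|_\Sigma$ has Hausdorff dimension at most $n-1-c$.

The first assertion also holds in every convex domain.

**Theorem 3.** If $\Omega\subset\mathbb R^n$ is bounded and has local Lipschitz constant at most $\varepsilon(n)$, then every Neumann eigenfunction, $-\Delta\varphi=\lambda\varphi$, satisfies
$$\mathcal H^{n-1}(\{\varphi=0\})\le C_\Omega\sqrt\lambda .$$

**Theorem 4.** In each case below there are a domain $\Omega\subset\mathbb R^n$, a ball $B$ centered at $x_0\in\partial\Omega$, and a harmonic function $u\not\equiv0$ in $H^1(\Omega\cap B)$ that satisfies the stated condition on $\partial\Omega\cap B$ and vanishes to infinite order at $x_0$.

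1. $n\ge3$, $\Omega$ is $C^1$, and $u=0$.
2. $n\ge3$, $\Omega$ is $C^1$, and $\partial_\nu u=0$.
3. $n\ge5$, $\Omega$ is convex, and $\partial_\nu u=0$.

For $n=3$ the boundaries in the first two cases are smooth away from $x_0$.

The first case answers the Dirichlet question above negatively. In the third case, the double of $\overline\Omega$ is an Alexandrov space of nonnegative curvature, and the even extension of $u$ is harmonic near $x_0$. So strong unique continuation fails on Alexandrov spaces, and hence on noncollapsed RCD spaces. The earlier counterexample of Deng and Zhao [DZ] is collapsed, and the noncollapsed question is raised in [V].

We do not settle Theorem 1 under the plain Dini condition, the convex case for $n=3,4$, or Theorem 2 for large Lipschitz constants.

### Methods

Theorems 1–3 follow from a Carleman estimate that never differentiates the normal. As in [LR], the weight is transversal to the boundary. The new ingredient is a second multiplier, concentrated in a thin layer, which makes the boundary terms coercive. The deduction of doubling follows [DF, B], and the counting of cubes in §4 follows [LMNN, T].

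For Theorem 4 we deform a cone as the scale decreases, and switch eigenfunctions where eigenvalues cross. Switching modes goes back to Pliś [P]; see also [KLP]. Climbing a spectrum through crossings appears in [Tu]. Here the operator is the Laplacian and only the boundary may move.

We use without proof:

- standard local estimates (Caccioppoli, trace, De Giorgi–Nash–Moser);
- interior unique continuation and the interior three-ball inequality [GL];
- perturbation theory for eigenvalues [Ka], including Hadamard's formula [H].

Notation introduced in §§5–6 is independent of that in §§2–4.

## 2. The Carleman estimate

Let $\Omega=\{x_n>h(x')\}$ with $h$ Lipschitz. Write $r=|x|$ and $y=x_n-h(x')$. Integrals $\int$ are over $\Omega$, and $\int_\partial$ over $\partial\Omega$. Given positive functions $s(r),\mu(r)$ and numbers $\tau_0\ge1$, $\delta>0$, define
$$r\tau'=-\mu\tau,\quad\tau(1)=\tau_0,\qquad\psi_0(r)=\int_r^1\tau(t)\frac{dt}t,\qquad k=\frac\tau r,\quad\kappa=sk,\quad\varepsilon=\delta s^3 .$$
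We use two weights $\psi$, on annuli $\mathcal A$.

- **Case I (pole on the boundary).** Here $d=0$ and $\mathcal A=\{0<r<1\}$. The function $s\le s_0$ is $C^2$ and satisfies $|r\partial_rs|+|(r\partial_r)^2s|\le2s$. We take $\mu=Ks$ and $\psi=\psi_0+\kappa x_n$.
- **Case II (pole inside).** Here $d=1/8$, $\mathcal A=\{1/64<r<1\}$, $s=d/r$, $\mu=1$ and $\psi=\psi_0$.

In both cases assume that, almost everywhere in $\mathcal A$,
$$r^{-1}|h(x')+d|+|\nabla h(x')|+|A-\mathrm{Id}|+r|\nabla A|\le\varepsilon .\tag{2.1}$$

**Proposition 2.1.** There are $K,s_0,\delta,\tau_*,C>0$, depending only on $n$, such that the following holds for $\tau_0\ge\tau_*$. Suppose $u\in H^1(\Omega)$ vanishes outside a compact subset of $\mathcal A\cap\{r\ge\rho\}$, and $Lu\in L^2(\Omega)$, $\partial_\nu u\in L^2(\partial\Omega)$. Then
$$\begin{aligned}&\int e^{2\psi}\Big[s\tau\big(|\nabla u|^2+k^2u^2\big)+\frac\rho rk^2u^2\Big]+\int_\partial e^{2\psi}r^2\kappa^3u^2\\&\qquad\le C\int e^{2\psi}r^2(Lu)^2+C\int_\partial e^{2\psi}r^2ks^{-3}(\partial_\nu u)^2 .\end{aligned}\tag{2.2}$$

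*Proof.* Until the last step assume $u\in H^2$. Implicit constants depend only on $n$, and not on $K$, provided $Ks_0\le1$. In both cases $s\le8$, $rk\ge1$, and
$$\begin{gathered}r|\nabla\log k|+r|\nabla\log s|\le C,\qquad|\nabla\psi|+r|\nabla^2\psi|\le Ck,\\ \partial_n\psi=\kappa+O(\varepsilon k+ky/r).\end{gathered}\tag{2.3}$$
Put $v=e^\psi u$, $G=e^\psi\partial_\nu u$, and
$$q=A\nabla\psi\cdot\nabla\psi,\qquad X=-r^2A\nabla\psi,\qquad m=(n-2-2\mu)\tau,$$
$$Sv=Lv+qv,\qquad Mv=2X\cdot\nabla v+mv,$$
$$Q=A\nabla v\cdot\nabla v-qv^2,\qquad E=|\nabla v|^2+k^2v^2 .$$
For a Lipschitz vector field $Y$ and function $p$, integration by parts gives
$$\int Sv\,(2Y\cdot\nabla v+pv)=\int\mathcal I[Y,p]+\int_\partial\mathcal B[Y,p],\tag{2.4}$$
where
$$\begin{aligned}\mathcal I[Y,p]&=(\operatorname{div}Y-p)Q-2(A\nabla v)_i\,\partial_iY^j\,\partial_jv+(Y\cdot\nabla A)\nabla v\cdot\nabla v\\&\qquad-(Y\cdot\nabla q)v^2-vA\nabla p\cdot\nabla v,\\ \mathcal B[Y,p]&=\partial_\nu v\,(2Y\cdot\nabla v+pv)-(Y\cdot\nu)Q .\end{aligned}$$

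**Step 1: the interior term.** Let $\sigma=s$ in Case I and $\sigma=\delta$ in Case II. Then $X=\tau x+O(\sigma\tau r)$ and $q=k^2+O(\sigma k^2)$. The gradients of the errors obey the same bounds divided by $r$. For $X=\tau x$, $q=k^2$ and $A=\mathrm{Id}$, the first four terms of $\mathcal I[X,m]$ add up to $\mu\tau(E+2(\partial_rv)^2)$. Since $|\nabla m|\le C\mu k$,
$$\mathcal I[X,m]\ge(\mu-C\sigma-C\mu/\tau)\,\tau E .\tag{2.5}$$
Also $L\psi+m/r^2=O(\mu k/r)$, so
$$e^\psi Lu=Sv+r^{-2}Mv+O(\mu k/r)\,v .\tag{2.6}$$

**Step 2: a second multiplier.** For a small constant $\eta=\eta(n)$ with $\eta s^2\le1/8$, set
$$a=\tfrac32\kappa,\quad b=(1+\eta s^2)\kappa,\quad\chi=e^{-ay},\quad w=r^2b\chi,\quad Z=2\partial_nv-av .$$
We abbreviate
$$\mathcal P=\int r^2(Sv)^2+r^{-2}(Mv)^2,\qquad\mathcal T=\int_\partial r^2s^3kE,\qquad\mathcal G=\int_\partial r^2ks^{-3}G^2,$$
$$\mathcal Y=\int r^2s^2\kappa^2\chi E,\qquad\mathcal R=\int r\kappa(1+ay)\chi E .$$
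We have $\nabla w=-aw\nabla y+O(r\kappa(1+ay)\chi)$, $\partial_ny=1$ and $\nabla y=e_n+O(\varepsilon)$. Hence, modulo terms whose integrals are $O(\mathcal R+\delta\mathcal Y)$,
$$\mathcal I[we_n,-aw]\equiv-(A\nabla v\cdot\nabla w)Z\equiv aw\,\partial_nv\,Z\equiv\tfrac12awZ^2+\partial_n\big(\tfrac12a^2wv^2\big).$$
Moreover $wZ\,Sv-\frac12awZ^2\le\frac w{2a}(Sv)^2\le\frac38r^2(Sv)^2$. With $\mathcal B_1=\mathcal B[we_n,-aw]+\frac12a^2w\nu_nv^2$, identity (2.4) therefore gives
$$\int_\partial\mathcal B_1\le\tfrac38\mathcal P+C(\mathcal R+\delta\mathcal Y).\tag{2.7}$$

**Step 3: the boundary terms.** On $\partial\Omega$ we have $\nu=-e_n+O(\varepsilon)$ and $X\cdot\nu=r^2(\kappa+O(\varepsilon k))$. Both $-\partial_\nu v$ and $\partial_nv$ equal $\kappa v+O(\varepsilon\sqrt E+|G|)$. Modulo $O\big(r^2k(\varepsilon E+|G|\sqrt E)\big)$, it follows that
$$\begin{aligned}\mathcal B[X,m]&\equiv-r^2\kappa(Q-2\kappa^2v^2)+\big[r^2\kappa\,\nabla'\psi\cdot\nabla'(v^2)-\kappa mv^2\big],\\ \mathcal B_1&\equiv r^2b\,(Q-2\kappa^2v^2)+\tfrac38r^2b\kappa^2v^2 .\end{aligned}$$
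Here $\nabla'$ is the gradient in $x'$, and we used $a\kappa-a^2/2=\frac38\kappa^2$. Apart from the square bracket, the sum is at least
$$r^2s^3k\Big(\eta\big(\tfrac12|\nabla v|^2-Ck^2v^2\big)+\tfrac38k^2v^2\Big)\ge c\,r^2s^3kE$$
once $\eta$ is fixed small.

In the square bracket, replace $\nabla'v$ by the gradient of $v(x',h(x'))$, and surface measure by $dx'$. The error is of the type already discarded. Integration by parts in $x'$ then bounds its integral by
$$C\int_{\mathbb R^{n-1}}r\kappa kv^2\big|_{y=0}\,dx'=-C\int\partial_n(r\kappa k\chi v^2)\le C\mathcal R .$$
The discarded terms total $O(\delta\mathcal T+\sqrt{\mathcal T\mathcal G})$. For small $\delta$, (2.7) now yields
$$\int_\partial\mathcal B[X,m]+\tfrac38\mathcal P\ge c\mathcal T-C(\mathcal G+\mathcal R+\delta\mathcal Y).\tag{2.8}$$

**Step 4: the layer.** We claim that
$$\mathcal Y\le C(\mathcal P+\mathcal T+\mathcal R).\tag{2.9}$$
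By (2.3), $X\cdot\nabla y=-r^2(\kappa+O(\varepsilon k+ky/r))$. Hence
$$\operatorname{div}(\kappa^2\chi X)\ge r^2\kappa^4\chi-Crk\kappa^2(1+ay)\chi .$$
Apply the divergence theorem to $\kappa^2\chi v^2X$ and use $2X\cdot\nabla v=Mv-mv$. This gives
$$\int r^2\kappa^4\chi v^2\le C(\mathcal T+\mathcal R)+\int\kappa^2\chi|v||Mv| .$$
By Cauchy–Schwarz, $\int r^2\kappa^4\chi v^2\le C(\mathcal P+\mathcal T+\mathcal R)$. This is the $v^2$ part of $\mathcal Y$.

For the gradient part, use (2.4) with $Y=0$ and $p=r^2s^2\kappa^2\chi$. It gives
$$\tfrac12\int p|\nabla v|^2\le\int p\big(qv^2+|v||Sv|+C\kappa|v||\nabla v|\big)+C(\mathcal T+\mathcal R).$$
Another application of Cauchy–Schwarz proves (2.9).

**Step 5: conclusion.** Add a small multiple of (2.9) to (2.8) and take $\delta$ small. Then
$$\int_\partial\mathcal B[X,m]+\tfrac25\mathcal P\ge c\mathcal T-C\mathcal G+c\mathcal Y-C\mathcal R\ge c\mathcal T-C\mathcal G-C\int s\tau e^{-c's^3\tau}E .$$
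The last inequality uses $r\kappa=s\tau$ and $\min_{t\ge0}(\xi-C(1+t))e^{-t}=-Ce^{-\xi/C}$ for $\xi\ge0$.

Choose $K$ large, then $s_0$ with $Ks_0$ small, and $\tau_*$ large. The last error term is then small compared with (2.5). In Case I this is because $\mu=Ks$, and in Case II because $s\ge1/8$. Expanding the square and using (2.4), we obtain
$$\int r^2(Sv+r^{-2}Mv)^2\ge\tfrac15\mathcal P+\int\mu\tau E+c\mathcal T-C\mathcal G .$$
The error in (2.6) contributes $O(\int\mu^2E)$ and is absorbed. So the right side of (2.2) controls $\mathcal P$ and all terms on the left except the one containing $\rho$.

In Case II that term is dominated by the others. In Case I we have $X\cdot\nu\ge0$, and therefore
$$\int\tau r^{-3}vMv\ge\int\big(m\tau r^{-3}-\operatorname{div}(\tau r^{-3}X)\big)v^2=\int(1+O(Ks))\,\tau^2r^{-3}v^2 .$$
Thus $\int\tau^2r^{-3}v^2\le4\int r^{-3}(Mv)^2\le4\mathcal P/\rho$. This proves (2.2) for $u\in H^2$.

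**Step 6: approximation.** Halve $\delta$, so that mollifications $h_j$ of $h$ satisfy the original hypothesis near $\operatorname{supp}u$. Identify their epigraphs with $\Omega$ by vertical shears. On these smooth domains solve
$$(L-1)u_j=(L-1)u,\qquad\partial_\nu u_j=g_j,$$
where the right side of the first equation is transported by the shear, and $g_j$ are smooth and tend to $\partial_\nu u$ in $L^2$. Then $u_j$ is locally $H^2$ up to the boundary. The transported coefficients converge boundedly almost everywhere, so $u_j\to u$ in $H^1$. Apply (2.2) to $\zeta u_j$, with $\zeta=1$ near $\operatorname{supp}u$, and pass to the limit. ∎

## 3. Proof of Theorem 1

After an affine change of variables and a dilation, we may assume that $x=0$, $A(0)=\mathrm{Id}$, $\nabla h(0)=0$, and $u$ is defined in $\Omega\cap B_1$. Put $\omega_1(r)=C(\omega(CR_0r)+R_0r)$. The left side of (2.1), with $d=0$, is at most $\omega_1$, and
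$$|Lu|\le\omega_1\big(r^{-1}|\nabla u|+r^{-2}|u|\big),\qquad|\partial_\nu u|\le\omega_1r^{-1}|u| .\tag{3.1}$$
Define
$$s(r)=2\int_0^2\Big(\frac{\omega_1(t)}\delta\Big)^{1/3}\frac{2rt}{r^2+t^2}\,\frac{dt}t .$$
The kernel is $\operatorname{sech}\log(r/t)$, so $s$ has the derivative bounds of Case I. In particular $s(r)\ge s(1)r^2$. Integrating only over $[r,2r]$ shows that $\omega_1\le\delta s^3$. For small $R_0$ we have $s\le\min(s_0,1/36)$ and $K\int_0^1s\,dr/r\le1$. Hence $\tau_0\le\tau\le3\tau_0$ and $|\psi-\psi_0|\le\tau_0/12$.

Let $\rho\le1/16$. Apply (2.2) to $\zeta u$, where $\zeta$ is radial, equals $1$ for $\rho/2\le r\le1/2$, and is supported in $\rho/4\le r\le3/4$. For large $\tau_0$ the terms coming from (3.1) are absorbed on the left. Since $|\partial_\nu\zeta|\le C\varepsilon|\nabla\zeta|$, the Caccioppoli and trace inequalities control the terms containing derivatives of $\zeta$. Writing $I(r)=I(0,r)$, we get
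$$\rho^{-2}e^{2\psi_0(2\rho)}I(2\rho)+e^{2\psi_0(1/4)}I(\tfrac14)\le Ce^{\tau_0/3}\Big(\rho^{-2}e^{2\psi_0(\rho/4)}I(\rho)+e^{2\psi_0(1/2)}I(1)\Big).$$
The part of the left side coming from $B_{\rho/2}$ is trivially bounded by the first term on the right.

Now $2\psi_0(1/4)-2\psi_0(1/2)\ge4\tau_0/3$. So the choice $\tau_0=C+\log(I(1)/I(1/4))$ absorbs the last term. What remains is $I(2\rho)\le Ce^{C\tau_0}I(\rho)$. Undoing the change of variables, and iterating this inequality a bounded number of times, proves the theorem. ∎

## 4. Proofs of Theorems 2 and 3

After localization we may assume that $\Omega=\{x_n>h(x')\}$, $h(0)=0$, and
$$|\nabla h|+|A-\mathrm{Id}|+|\nabla A|\le\varepsilon_0\quad\text{in }B_1,$$
where $\varepsilon_0$ will be chosen small depending on $n$. Let $u$ be a nonconstant solution of $Lu=0$ in $\Omega\cap B_1$ with $\partial_\nu u=0$ on $\partial\Omega\cap B_1$. All balls below lie in $B_1$. For $x\in\partial\Omega$ set
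$$N_u(x,r)=\log\frac{I(x,2r)}{I(x,r)},\qquad\|u\|_{x,r}=\big(r^{-n}I(x,r)\big)^{1/2}.$$

**Lemma 4.1.** For every $\eta>0$, if $\varepsilon_0\le\varepsilon_0(n,\eta)$, then
$$1+N_u(x,r)\le(1+\eta)\big(1+N_u(x,2r)\big).$$

*Proof.* Rescale to $x=0$, $r=1/4$. Use Case I with a small constant $s$, which is allowed for small $\varepsilon_0$. For $1/8\le|x|\le1$ we have $\psi=-\tau_0\log|x|+O(s\tau_0)$. Take a radial cutoff supported in $[(1-2s)/4,\,1-s]$ and equal to $1$ on $[(1-s)/4,\,1-2s]$. As in §3,
$$4^{\tau_0}I(\tfrac12)\le C_se^{Cs\tau_0}\big(16^{\tau_0}I(\tfrac14)+I(1)\big).$$
Choose $\tau_0$ by $(\log4-Cs)\tau_0=N_u(0,\frac12)+C_s'$, so that the last term is absorbed. Then
$$N_u(0,\tfrac14)\le(1+C's)N_u(0,\tfrac12)+C_s'' .$$
With $C's\le\eta/2$, this proves the lemma when $N_u(0,\frac12)\ge N_1(n,\eta)$.

If the lemma failed in the remaining range, take counterexamples with $\varepsilon_0\to0$ and $I(1)=1$. A subsequence converges in $L^2$ on smaller balls to a Neumann harmonic function on the half-ball with $I(1)\le1$ and $I(1/2)\ge e^{-N_1}$. Its even extension is harmonic, so $I(1/2)^2\le I(1/4)I(1)\le I(1/4)$. This contradicts the failure of the inequality. ∎

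**Lemma 4.2.** For small $\varepsilon_0=\varepsilon_0(n)$ and $x\in\partial\Omega$, there are $C$ and $\vartheta\in(0,1)$ such that
$$\|u\|_{x,r}\le C\,t^{\vartheta}\,\|u\|_{x,16r}^{1-\vartheta}$$
for each of the following choices of $t$.

(a) $t=r^{-n/2}\|u\|_{L^2(B)}$, where $B\subset\Omega\cap B(x,r)$ is a ball. The constants depend on $n$ and on the ratio of the radii.

(b) $t=\sup_{\partial\Omega\cap B(x,4r)}|u|$. The constants depend only on $n$.

*Proof.* (a) Rescale to $r=1/8$ and put the origin at $x+re_n$. Case II, with a cutoff equal to $1$ between the radii $1/32$ and $1/2$, gives
$$\|u\|_{L^2(\Omega\cap B_{1/4})}\le Ce^{60\tau_0}\|u\|_{L^2(B_{1/16})}+Ce^{-2\tau_0}\|u\|_{L^2(\Omega\cap B_1)} .$$
Optimize in $\tau_0$, and connect $B$ to $B_{1/16}$ by a chain of interior three-ball inequalities.

(b) Normalize $x=0$, $r=1$ and $\|u\|_{0,16}=1$. Let $u_t$ be $u$ truncated at the levels $\pm t$. Testing the equation with $\zeta^2u_t$ gives $\int_{\Omega\cap B_4}|\nabla u_t|^2\le Ct$. The function $\tilde u=(u-u_t)\mathbf 1_\Omega$ lies in $H^1(B_4)$, and the Neumann condition gives $\|L\tilde u\|_{H^{-1}(B_4)}\le C\sqrt t$. So $\tilde u$ is within $C\sqrt t$, in $H^1$, of a solution in the whole ball $B_4$. That solution is $O(\sqrt t)$ in $L^2(B_4\setminus\Omega)$. Apply interior three-ball inequalities to it. ∎

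### Counting cubes

Fix a small cube $Q_0\subset\mathbb R^{n-1}$ centered at $0$. For a closed dyadic subcube $Q$ of side $\ell$, let $\Sigma_Q$ be the graph over $Q$ and $x_Q$ the point over its center. Put $\widehat Q=\{x'\in Q,\ 0\le y\le\ell\}$ and $r_Q=100n\ell$. Define
$$\mathcal N(Q)=1+\sup_{c\in\mathbb R}\ \sup_{x\in\Sigma_Q}N_{u-c}(x,r_Q).$$
This is finite, because $u$ is not constant on any ball. Let $\mathcal N^*(Q)=\mathcal N(Q)$ if $u$ has a zero in $\widehat Q$, and $\mathcal N^*(Q)=0$ otherwise.

Lemma 4.1 and Lemma 4.2(b), applied at $x_Q$ with radius $\ell/8$, give
$$\sup_{\Sigma_Q}|u-c|\ge e^{-C\mathcal N(Q)}\|u-c\|_{x,r_Q}\qquad(x\in\Sigma_Q,\ c\in\mathbb R).\tag{4.1}$$

Divide $Q$ into $P=2^{j(n-1)}$ equal cubes $q$. We fix $j=j(n)$ below, and then take $\eta$ in Lemma 4.1 so small that $(1+\eta)^j(P-1)\le P-\frac34$. In particular $(1+\eta)^j\le2$. Every $q$ satisfies $\mathcal N(q)\le(1+\eta)^j\mathcal N(Q)$.

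Some $q$ has $\operatorname{osc}_{\Sigma_q}u\ge n^{-1}2^{-j}\operatorname{osc}_{\Sigma_Q}u$. For this $q$, every $c$, and every $x\in\Sigma_q$,
$$\sup_{\Sigma_Q}|u-c|\le C2^j\sup_{\Sigma_q}|u-c|\le C2^j\|u-c\|_{x,r_q}.$$
By (4.1), $\sum_{i=1}^jN_{u-c}(x,2^{-i}r_Q)\le C(\mathcal N(Q)+j)$. Lemma 4.1 then gives $\mathcal N(q)\le C_1(\mathcal N(Q)/j+1)$ with $C_1=C_1(n)$. Put $N_0=4C_1$ and take $j\ge N_0$. Then
$$\mathcal N(q)\le\tfrac14\big(\mathcal N(Q)+N_0\big).$$

If $\mathcal N(Q)\le N_0$, then (4.1) with $c=0$ and the Hölder estimate show that $u$ has no zero in some $\widehat q$, provided $j=j(n)$ is large. Combining these facts,
$$\sum_q\mathcal N(q)\le\big(P-\tfrac12\big)\mathcal N(Q)+N_0,\qquad\sum_q\mathcal N^*(q)\le\big(P-\tfrac14\big)\mathcal N^*(Q).\tag{4.2}$$
Let $\mathcal D_i$ be the family of $P^i$ cubes obtained from $Q_0$ by $i$ such subdivisions.

### Proof of Theorem 2

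By (4.2), at most $(P-\frac14)^i\mathcal N(Q_0)$ cubes of $\mathcal D_i$ carry a zero of $u$. Applied to $u$ minus a constant, this proves the second assertion.

By (4.2), the averages of $\mathcal N$ over $\mathcal D_i$ are bounded. By Fatou's lemma, almost every $x'$ lies in arbitrarily small cubes $Q$ along which $\mathcal N(Q)$ is bounded.

Put $\tilde u(x')=u(x',h(x'))$. The Rellich estimate
$$\int_Q|\nabla\tilde u|^2\le C\ell^{n-3}\|u-c\|_{x_Q,r_Q}^2$$
follows from (2.4) with $q=p=0$ and $Y=e_n$, applied to a cutoff of $u-c$ and justified as in Step 6. Suppose that a point $x'$ as above is a density point of $\{\nabla\tilde u=0\}$. Let $c_Q$ be the mean of $\tilde u$ on $Q$. The Poincaré and Cauchy–Schwarz inequalities give
$$|Q|^{-1}\int_Q|\tilde u-c_Q|=o\big(\|u-c_Q\|_{x_Q,r_Q}\big).$$
By the Hölder estimate the same holds for $\sup_Q|\tilde u-c_Q|$, contradicting (4.1). This proves the first assertion.

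The subdifferential of a convex function is continuous at each point of differentiability. So near almost every boundary point, a convex domain is a graph with arbitrarily small Lipschitz constant, and the local result applies. ∎

### Proof of Theorem 3

We use the following estimate [DF, L]. If $u$ is harmonic in $4B$ and $B$ has radius $\rho$, then
$$\mathcal H^{n-1}(\{u=0\}\cap B)\le C\rho^{n-1}\Big(1+\log\frac{\|u\|_{L^2(4B)}}{\|u\|_{L^2(B)}}\Big).\tag{4.3}$$
Let $A=\mathrm{Id}$. Cover $\widehat Q\cap\{y\ge2^{-j}\ell\}$ by boundedly many balls $B$ of radius comparable to $\ell$ with $4B\subset\Omega$. By Lemmas 4.1 and 4.2(a), the logarithm in (4.3) is at most $C\mathcal N(Q)$. Hence (4.2) gives
$$\mathcal H^{n-1}(\{u=0\}\cap\widehat Q_0)\le C\sum_i\sum_{Q\in\mathcal D_i}\mathcal N^*(Q)\ell(Q)^{n-1}\le C\mathcal N(Q_0)\ell(Q_0)^{n-1}.\tag{4.4}$$

For $\lambda>0$, apply this in dimension $n+1$ to $U=e^{\sqrt\lambda t}\varphi(x)$ on $\Omega\times\mathbb R$. Since $\int\varphi=0$, for every constant $c$,
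$$\|U-c\|_{L^2(\Omega\times(-2,2))}\le e^{C\sqrt\lambda}\|U-c\|_{L^2(\Omega\times(-1,1))}.$$
Lemma 4.2(a) and finitely many interior three-ball inequalities propagate smallness from any interior ball of fixed radius to all of $\Omega\times(-1,1)$. Therefore, at a fixed small scale, $\mathcal N(Q_0)\le C\sqrt\lambda$ for every boundary cube, and the logarithm in (4.3) is at most $C\sqrt\lambda$ for every interior ball. Sum (4.3) and (4.4) over a finite cover of $\overline\Omega\times[-\frac12,\frac12]$. ∎

## 5. From a path of cones to infinite-order vanishing

Fix $n\ge3$ and either the Dirichlet or the Neumann condition.

A *profile* is a function $f$ on $\mathbb R^{n-1}$ that is positively homogeneous of degree one and smooth off the origin. It is *strictly convex* if its Hessian is nonnegative of rank $n-2$ off the origin. The cone $\{x_n>f(x')\}$ has a cross-section $\Sigma_f\subset S^{n-1}$. An eigenfunction $\varphi$ on $\Sigma_f$ with eigenvalue $\lambda=\gamma(\gamma+n-2)$, $\gamma\ge0$, gives the homogeneous solution $r^\gamma\varphi$. We call $\gamma$ an *exponent* of $f$.

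We transplant everything to $\mathbb H=\{x_n>0\}$. If $g$ is Lipschitz and $|\partial_ng|\le\frac12$, then $x\mapsto(x',x_n+g(x))$ is a bi-Lipschitz map of $\mathbb H$ onto $\{x_n>g(x',0)\}$. It turns the Laplacian into $L_g=\operatorname{div}A_g\nabla$, where $A_g$ is a smooth function of $\nabla g$. The boundary condition is always part of the weak formulation. Profiles are regarded as functions on $\mathbb H$ independent of $x_n$.

A *climbing path* is a family $(f_a,\Phi_a)_{a\ge0}$ of uniformly Lipschitz profiles and nonzero homogeneous solutions of degrees $\gamma_a>0$, such that:

- $\nabla f_a\in L^\infty$, $\Phi_a\in L^2_{\rm loc}(\mathbb H)$ and $\gamma_a$ depend continuously on $a$;
- $\gamma_a\to\infty$.

**Proposition 5.1.** Suppose a climbing path satisfies one of the following conditions.

(a) $\|\nabla f_a\|_\infty\to0$ as $a\to\infty$.

(b) All $f_a$ are strictly convex, and on each compact parameter interval there is $c>0$ such that
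$$f_a-f_{a'}\ge c\,\|\nabla(f_a-f_{a'})\|_\infty|x'|>0\qquad(a<a',\ x'\ne0).$$

Then there are a Lipschitz function $h$ and a nonzero $H^1$ harmonic function in $\{x_n>h\}$ near $(0,h(0))$ that satisfies the boundary condition and vanishes to infinite order at that point. In case (a), $h$ is $C^1$ and smooth off $0$. In case (b), $h$ is convex.

*Proof.* Let $V_\beta$ be the space on $\mathbb H$ with norm
$$\|w\|_\beta^2=\int\big(|\nabla w|^2+r^{-2}w^2\big)r^{2-n-2\beta},$$
with zero trace in the Dirichlet case. Let $W_\beta=(V_{2-n-\beta})^*$. If $\beta>0$ is not an exponent of $f$, then $L_f:V_\beta\to W_\beta$ is an isomorphism [Ko]. This follows by expanding in eigenfunctions and taking the Fourier transform in $\log r$. The isomorphism persists under small $L^\infty$ changes of the coefficients.

Fix a parameter $a_*>0$, with data $f_*,\Phi_*,\gamma$. Steps 1–4 show how to pass from any $a_-<a_*$ to any $a_+>a_*$ in a neighborhood of $a_*$. Constants may depend on $a_*$.

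**Step 1: a transfer matrix.** Let $\mathcal E$ be the finite-dimensional space of solutions for $f_*$ that are homogeneous of degree $\gamma$. Choose $0<\sigma<\min(1,\gamma/2)$ so that $[\gamma-2\sigma,\gamma+2\sigma]$ contains no other exponent. Put
$$\beta=\gamma-\sigma,\qquad V=V_{\gamma-\sigma}+V_{\gamma+\sigma},\qquad W=W_{\gamma-\sigma}+W_{\gamma+\sigma}.$$
Then $L_{f_*}:V\to W$ is onto, with kernel $\mathcal E$. Let $\pi:V\to\mathcal E$ be the orthogonal projection for the norm of $L^2(1<r<2)$, and let $\Theta w=2^\gamma w(\cdot/2)$.

For $A$ close to $A_{f_*}$ in $L^\infty$ and $e\in\mathcal E$, there is a unique $U=U(A,e)\in V$ with $\operatorname{div}A\nabla U=0$ and $\pi U=e$. It depends smoothly on $A$. Define
$$T(A)e=\pi\Theta U(A,e).$$
Then $T(A_{f_*})=\mathrm{Id}$, and every solution $U\in V$ satisfies
$$\pi\Theta^{j+1}U=T\big(A(2^{-j}\cdot)\big)\,\pi\Theta^jU .\tag{5.1}$$
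The same construction works with $\sigma/2$ in place of $\sigma$, and by uniqueness it gives the same solutions. Comparing the two weights, we find
$$|T(A)-T(A')|\le C2^{-\sigma j/2}\|A-A'\|_\infty\quad\text{if }A=A'\text{ on }\{2^{-j}<r<2^j\}.\tag{5.2}$$

**Step 2: the boundary controls every direction.** For a profile $b$, put $H(b)=\frac d{dt}T(A_{f_*+tb})|_{t=0}$. The eigenvectors of $T(A_{f_*+tb})$ are the projections of homogeneous solutions, and its eigenvalues are $2^{\gamma-\gamma_i(t)}$. Identify $\mathcal E$ with an eigenspace on $\Sigma=\Sigma_{f_*}$. Hadamard's formula for a multiple eigenvalue says that the derivatives of the eigenvalue branches, with their limiting eigenfunctions, diagonalize the form
$$\pm\int_{\partial\Sigma}\mathsf v\,\big(\nabla\varphi\cdot\nabla\tilde\varphi-\lambda\varphi\tilde\varphi\big).\tag{5.3}$$
Here $\mathsf v$ is the outward normal velocity, and the sign is plus for Neumann and minus for Dirichlet. So $\langle H(b)\varphi,\tilde\varphi\rangle_{L^2(\Sigma)}$ is a fixed nonzero multiple of (5.3) with $\mathsf v=b\nu_n$. This $\mathsf v$ can be any smooth function on $\partial\Sigma$.

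We claim that $b\mapsto H(b)\Phi_*$ maps onto $\mathcal E$. Otherwise there are nonzero $\varphi,\tilde\varphi\in\mathcal E$ with $\nabla\varphi\cdot\nabla\tilde\varphi=\lambda\varphi\tilde\varphi$ on $\partial\Sigma$.

In the Dirichlet case, one of the two then has zero Cauchy data on an open set, which is impossible.

In the Neumann case we may assume $\varphi>0$ somewhere on $\partial\Sigma$. The gradient flow of $\varphi$ preserves $\partial\Sigma$. Along it $\varphi$ is nondecreasing and $\frac d{dt}\tilde\varphi=\lambda\varphi\tilde\varphi$. Since $\tilde\varphi$ is bounded, it must vanish on $\partial\Sigma\cap\{\varphi>0\}$. Again it has zero Cauchy data on an open set. This proves the claim.

Choose $b_i$ such that the vectors $H(b_i)\Phi_*$ form a basis of $\mathcal E$, and put $b_p=\sum p_ib_i$. The map $p\mapsto e^{H(b_p)}\Phi_*$ is a diffeomorphism on a small closed ball $\mathcal U$ about $0$. By Brouwer degree there is $\eta_0>0$ with this property:

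> $(*)$ Every continuous map $\mathcal U\to\mathcal E$ that is uniformly within $\eta_0$ of $p\mapsto e^{H(b_p)}\Phi_*$ takes all values within $\eta_0$ of $\Phi_*$.

**Step 3: a model transition.** Let $f_\pm,\Phi_\pm,\gamma_\pm$ be the data at $a_\pm$, and put $\delta=\max_\pm\|\nabla(f_\pm-f_*)\|_\infty$. For a large integer $J$ let $f_p=f_*+b_p/J$. The model passes from $f_-$ to $f_p$, stays there for about $J$ dyadic scales, and then passes to $f_+$.

Fix a smooth cutoff $\xi$ equal to $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Define
$$\mathsf j(f,f')=\begin{cases}\xi(x_n)\,\xi(|x'|)\,(f'-f)&\text{in case (a)},\\ \xi(x_n)\,\big(f'-f+\min_{|x'|=1}(f-f')\big)_+&\text{in case (b)},\end{cases}$$
$$g_p=f_-+\mathsf j(f_-,f_p)+2^{-J}\,\mathsf j(f_p,f_+)(2^J\cdot).$$
In case (b), take $J$ so large that $f_p$ is convex and the pairs $(f_-,f_p)$, $(f_p,f_+)$ satisfy the inequality in (b) with $c/2$. Then $g_p(\cdot,0)$ is locally a maximum of convex functions, so it is convex.

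In both cases $\nabla g_p=\nabla f_*+O(\delta+1/J)$. For a constant $c_0>0$,
$$\nabla g_p=\nabla f_-\ \ (r>2),\qquad\nabla g_p=\nabla f_p\ \ (2^{1-J}<r<c_0),\qquad\nabla g_p=\nabla f_+\ \ (r<c_02^{-J}).$$

Using the inverse $L_{g_p}^{-1}:W_\beta\to V_\beta$, put
$$U_p=\Phi_--L_{g_p}^{-1}(L_{g_p}-L_{f_-})\Phi_-\in V .$$
Then $L_{g_p}U_p=0$ and $\pi U_p=\pi\Phi_-+O(\delta+1/J)$. By (5.2), for $0\le j<J$,
$$T\big(A_{g_p}(2^{-j}\cdot)\big)=\mathrm{Id}+\frac{H(b_p)}J+O\Big(J^{-2}+(\delta+J^{-1})\,2^{-\sigma\min(j,J-j)/2}\Big).$$
Multiplying these matrices and using (5.1) gives $\pi\Theta^JU_p=e^{H(b_p)}\pi\Phi_-+O(\delta+1/J)$.

For a solution $w$ of $L_{f_+}w=0$ in $V_\beta(B_{c_0}^+)$, consider its expansion in homogeneous solutions. Let $\Pi w$ be $\pi$ applied to the part with exponents in $(\gamma-\sigma,\gamma+\sigma)$. The map $\Pi$ is bounded uniformly for small $\delta$, and $\Pi U(A_{f_+},e)=e$. Since $U(A,e)$ is Lipschitz in $A$,
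$$\Pi\Theta^JU_p=e^{H(b_p)}\pi\Phi_-+O(\delta+1/J).\tag{5.4}$$
Choose the neighborhood of $a_*$ small, and then $J$ large. We can arrange that (5.4) is within $\eta_0/2$ of $e^{H(b_p)}\Phi_*$ on $\mathcal U$, and that $|\pi\Phi_+-\Phi_*|<\eta_0$.

**Step 4: inserting the model.** Say that $(g,u)$ *ends in* $(f,\Phi)$ if:

- $g-f$ is constant near $0$;
- $L_gu=0$ in $B_1^+$, with no condition on the spherical boundary;
- $tu-\Phi\in V_{\beta'}(B_1^+)$ for some $t>0$ and some $\beta'$ greater than the degree of $\Phi$.

Suppose $(g,u)$ ends in $(f_-,\Phi_-)$. Normalize $t=1$, and let $g-f_-$ be constant in $B_{r_0}^+$.

First we construct a bounded operator $\mathsf G$ that solves $L_gz=\operatorname{div}F$ with $z\in V_{\beta'}(B_1^+)$, for $F\in L^2$ vanishing in $B_{r_0}^+$. Solve in $H^1$ with zero data on the sphere. Then subtract a solution of the homogeneous equation to cancel the finitely many terms of exponent at most $\beta'$ in the expansion at $0$. For this we need the corresponding coefficient functionals to be linearly independent on homogeneous-equation solutions in $B_1^+$.

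Work in the physical domain, with the vertex as origin. A linear relation between the functionals can be written as $\int z\mathsf g=0$, where $\mathsf g=\zeta(r)\sum c_i\varphi_i$ and $\zeta\ge0$ is supported in a shell within the conical part. Solve $-\Delta w=\mathsf g$ with the lateral boundary condition and $w=0$ on the outer boundary. The identity $\int\nabla w\cdot\nabla z=\int\mathsf gz$ holds when $z$ vanishes on the outer boundary. It also holds when $z$ is a solution, since both sides are zero. Hence it holds for all admissible $z$.

Thus $w$, extended by zero, is harmonic across the outer boundary, so it vanishes beyond the shell. Testing with $z=r^{\gamma_i}\varphi_i$, cut off beyond the shell, gives $c_i=0$. So $\mathsf G$ exists.

For $\rho<r_0/2$ put
$$g_{p,\rho}=\rho\,g_p(\cdot/\rho),\qquad\tilde g=g+g_{p,\rho}-f_-,$$
$$D=L_g-L_{f_-},\qquad K=L_{g_{p,\rho}}^{-1}\big(L_{g_{p,\rho}}-L_{f_-}\big).$$
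The two perturbations of $L_{f_-}$ have disjoint supports, so $L_{\tilde g}=L_{g_{p,\rho}}+D$. Hence
$$L_{\tilde g}(z-Kz)=L_gz-DKz .$$
Since $Kz$ depends only on $z|_{B_{2\rho}^+}$, we have $\|K\|_{V_{\beta'}\to V_\beta}\le C\rho^{\beta'-\beta}$ and $\|Ku\|_\beta\to0$ as $\rho\to0$. For small $\rho$, the equation $z'=\mathsf GDK(u+z')$ is solved by contraction, and $\|z'\|_{\beta'}\to0$.

Put $\tilde u=(1-K)(u+z')$. Then $L_{\tilde g}\tilde u=0$. The origin is removable, because $\tilde u\in H^1$ and a point has zero capacity. As $\rho\to0$, uniformly in $p$,
$$\|\tilde u-u\|_{V_\beta(B_1^+)}\to0,\qquad\rho^{-\gamma_-}\tilde u(\rho\,\cdot)\to U_p\ \text{ in }V_\beta(B_2^+).$$
The second limit holds because $u+z'-\Phi_-$ is bounded in $V_{\beta'}$ and $\beta'>\gamma_-$.

The coefficients are bounded and continuous in measure with respect to $p$. So all the operators above are strongly continuous in $p$. By (5.4) and $(*)$, for each small $\rho$ there is a $p$ with
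$$\Pi\Theta^J\big(\rho^{-\gamma_-}\tilde u(\rho\,\cdot)\big)=\pi\Phi_+ .$$
The map $\pi$ is injective on solutions for $f_+$ in $V$. Thus the expansion of $\tilde u$ at $0$ consists of a positive multiple of $\Phi_+$ and terms with exponents above $\gamma+\sigma$. That is, $(\tilde g,\tilde u)$ ends in $(f_+,\Phi_+)$.

**Step 5: iteration.** The neighborhood of $a_*$ chosen in Step 3 does not depend on $(g,u)$. Take these neighborhoods to be short intervals centered at $a_*$, and choose a minimal locally finite subcover of $[1,\infty)$. This yields $a_0<a_0^*<a_1<a_1^*<\cdots\to\infty$, with $a_i$ and $a_{i+1}$ in the neighborhood of $a_i^*$. We also require $\delta,1/J\le1/a_i^*$ at the $i$th step.

Start from $(g_0,u_0)=(f_{a_0},\Phi_{a_0})$ and apply Step 4 repeatedly. Choose $\rho_i\to0$ so fast that $\|u_{i+1}-u_i\|_{V_{\beta_i}(B_1^+)}\le c\,2^{-i}$, with $c$ small. Here $\beta_i>0$ and $\beta_i\to\infty$.

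Then $g_i\to g$ uniformly and $\nabla g_i\to\nabla g$ boundedly almost everywhere. Also $u_i\to u\ne0$ in $H^1$, and $L_gu=0$. The limit lies in $V_\beta(B_1^+)$ for every $\beta$, so it vanishes to infinite order.

Put $h=g(\cdot,0)$. In case (a), $h$ is smooth off $0$ and $\nabla h\to0$ at $0$. In case (b), each insertion preserves convexity, so $h$ is convex. ∎

## 6. Proof of Theorem 4

It suffices to construct climbing paths satisfying (a) in $\mathbb R^3$ and (b) in $\mathbb R^5$. Higher dimensions follow by taking products with a Euclidean space.

### 6.1. The $C^1$ examples

Use the profiles $f=|x'|\cot R$. Their cross-sections are the caps $\{\theta<R\}\subset S^2$, in polar coordinates $(\theta,\phi)$. For a fixed angular factor, the eigenvalues are simple and the eigenfunctions depend continuously on $R$.

Let $k$ be large, even in the Neumann case and odd in the Dirichlet case. At $R=\pi/2$ take the solution of degree $k$ given by
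$$\operatorname{Re}(x_1+ix_2)^k\quad\text{(Neumann)},\qquad x_3\operatorname{Re}(x_1+ix_2)^{k-1}\quad\text{(Dirichlet)}.$$
Its eigenvalue branch satisfies $\mu(R)\ge(k-1)^2$ for all $R$, because of its angular factor.

Let $\lambda(R)$ be the branch through the zonal harmonic of degree $k+2$. Then $\lambda(\pi/2)=(k+2)(k+3)>\mu(\pi/2)$. Put $t=2R/\pi\in(1,2)$. The ratio $\sin(t\vartheta)/\sin\vartheta$ decreases from $t$ to $\sin R$ on $(0,\pi/2]$. Substituting $\theta=t\vartheta$ in the min–max formula gives
$$\lambda(R)\le\frac{\pi}{2R\sin R}\,(k+2)(k+3).$$
The first factor is less than $1$ for $R$ slightly above $\pi/2$. So the two branches first cross at some $R_k>\pi/2$, and $R_k\to\pi/2$ as $k\to\infty$.

Now form the following path.

1. Follow $\mu$ from $\pi/2$ to $R_k$.
2. Within the eigenspace at $R_k$, move linearly to the zonal eigenfunction.
3. Follow $\lambda$ back to $\pi/2$.
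4. Within the eigenspace of degree $k+2$, move linearly to the starting polynomial for $k+2$.

All eigenvalues on this path are at least $(k-1)^2$. Concatenating over $k,k+2,\dots$ gives a climbing path satisfying (a). This proves the first two cases of Theorem 4.

### 6.2. The convex example

Now the cones must increase. By (5.3), enlarging a domain raises a Neumann eigenvalue if the enlargement takes place where $|\nabla\varphi|^2>\lambda\varphi^2$. For eigenfunctions concentrated near the boundary, this effect is strong enough to reach infinite degree with a finite total enlargement.

Let $k$ be large, $1\le\alpha\le2$, and $\epsilon_0=k^{-21/10}$. Let $l<m$ be integers in $[k/40,k]$. For $z=|z|e^{i\phi}\in\mathbb C$ and $0\le\epsilon\le\epsilon_0$, consider the Neumann problem on the cone
$$\{x_3>|z|(\alpha-\epsilon\cos2m\phi)\}\subset\mathbb R^3 .\tag{6.1}$$
For $\epsilon=0$, let $\gamma_l(\alpha)$ be the least exponent with angular factor $e^{il\phi}$. For general $\epsilon$, let $\gamma_A,\gamma_B$ be the least exponents in the symmetry classes
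$$A:\ \varphi(\phi+\tfrac\pi m)=e^{il\pi/m}\varphi(\phi),\qquad B:\ \varphi(\phi+\tfrac\pi m)=-\varphi(\phi),\ \ \varphi(-\phi)=\varphi(\phi).$$

**Lemma 6.1.** We have
$$\gamma_{l+1}-\gamma_l=\sqrt{1+\alpha^2}+O(k^{-2/3}).\tag{6.2}$$
The exponents $\gamma_A,\gamma_B$ are simple in their classes. They equal $\gamma_l,\gamma_m$ at $\epsilon=0$, differ from these values by $o(1)$ for $\epsilon\le\epsilon_0$, and satisfy
$$|\partial_\alpha\gamma_A|+|\partial_\alpha\gamma_B|\le Ck,\qquad\partial_\epsilon(\gamma_B-\gamma_A)\le-ck^{5/3}.\tag{6.3}$$

*Proof.* **The round cap.** Let $\cot R=\alpha$. For $\epsilon=0$ the radial problem has the quadratic form
$$\int_0^R\Big(F'^2+\frac{l^2F^2}{\sin^2\theta}\Big)\sin\theta\,d\theta,\qquad\int_0^RF^2\sin\theta\,d\theta=1 .$$
A test function supported within $k^{-2/3}$ of $R$ shows that the least eigenvalue is $\lambda_l=l^2/\sin^2R+O(k^{4/3})$. Treating $l$ as a real parameter,
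$$\frac{2l}{\sin^2R}\le\partial_l\lambda_l=2l\int_0^R\frac{F^2}{\sin\theta}\,d\theta\le\frac{2\lambda_l}l .$$
This gives (6.2).

Any normalized eigenfunction with eigenvalue $l^2/\sin^2R+O(k^{4/3})$ satisfies
$$\int_0^R\big(F'^2+k^2(R-\theta)F^2\big)\sin\theta\,d\theta=O(k^{4/3}).$$
In the variable $t=k^{2/3}(R-\theta)$, the functions $k^{-1/3}F$ are therefore locally precompact, with no loss of mass at infinity. Their limits as $k\to\infty$ are Neumann eigenfunctions of an Airy operator $-\partial_t^2+ct$ on the half-line. Its eigenvalues are simple, and its eigenfunctions do not vanish at $0$. It follows that the first two radial eigenvalues differ by at least $ck^{4/3}$, and that the ground state satisfies
$$F(R)^2\ge ck^{2/3},\qquad F^2\le Ck^{2/3}\ \text{ on }[R-1/k,R].$$
Class $A$ contains the angular frequencies $l+2m\mathbb Z$, and class $B$ the odd multiples of $m$. So in each class the lowest eigenvalue is separated from the rest by at least $ck$.

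**The derivative at $\epsilon=0$.** In (5.3) the velocity is $\mathsf v=\sin^2R\cos2m\phi$. Taking $\varphi$ proportional to $Fe^{il\phi}$ and to $F\cos m\phi$, respectively, we get
$$\partial_\epsilon\lambda_A=0,\qquad\partial_\epsilon\lambda_B=-\tfrac12\sin^3R\ F(R)^2\Big(\frac{m^2}{\sin^2R}+\lambda_m\Big)\le-ck^{8/3}.$$

**The derivative for $\epsilon\le\epsilon_0$.** Pull the cross-section back to the round cap, changing $\theta$ only in the layer $R-1/k<\theta<R$. The first and second $\epsilon$-derivatives of the coefficients of the energy form $\mathfrak a_\epsilon$ and the mass form $\mathfrak m_\epsilon$ are $O(k)$ and $O(k^2)$, and they are supported in that layer. The relevant eigenvalues move by $O(k^3\epsilon)=o(k)$, so the gap persists.

Put $\|v\|^2=\int|\nabla v|^2+k^2|v|^2$. The normalized unperturbed ground state $\varphi_0$ has norm $O(k^{5/6})$ on the layer. Write the perturbed ground state as $\varphi_0+v$, with $v\perp\varphi_0$, and let $\mathfrak b=\mathfrak a_\epsilon-\lambda_\epsilon\mathfrak m_\epsilon$. The gap and $k\epsilon=o(1/k)$ give
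$$\frac ck\|v\|^2\le\mathfrak b(v,v)=-\mathfrak b(\varphi_0,v)\le Ck\epsilon\,k^{5/6}\|v\| .$$
Hence $\|v\|=o(k^{5/6})$. The formula
$$\partial_\epsilon\lambda=\frac{(\partial_\epsilon\mathfrak a_\epsilon-\lambda\,\partial_\epsilon\mathfrak m_\epsilon)(\varphi,\varphi)}{\mathfrak m_\epsilon(\varphi,\varphi)}\tag{6.4}$$
now shows that $\partial_\epsilon\lambda$ differs from its value at $0$ by $o(k^{8/3})$. This gives the second bound in (6.3).

Finally, a change of $\alpha$ is generated by a vector field with bounded $C^1$ norm. So $|\partial_\alpha\lambda|\le C\lambda$, which gives the first bound. ∎

**Profiles in $\mathbb R^5$.** For $(z,w)\in\mathbb C^2$ and $\eta\ge0$, put $\zeta=(z,\eta w)$ and
$$f(z,w)=|\zeta|\Big(\alpha-\epsilon\operatorname{Re}\big(z/|\zeta|\big)^{2m}\Big).$$
For $\eta>0$ this is a strictly convex profile, because $\epsilon m^2=o(1)$. It is convex and even in $w$, so it is nondecreasing in $\eta$.

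Call a $C^1$ arc of parameters *admissible* if $\eta>0$, $\dot\eta\le0$ and $\dot\alpha<-|\dot\epsilon|$. A locally finite concatenation of admissible arcs satisfies condition (b). The integer $m$ may change whenever $\epsilon=0$.

For $\eta=0$ the cone is the product of (6.1) with $\mathbb R^2$. Fix an integer $N\ge0$ and the angular factor $\cos(N\arg w)$. By separation of variables, the exponents are $\gamma_i+N+2j$, where $j\ge0$ and $\gamma_i$ runs over the exponents of (6.1). Thus the least exponents in the two classes are $\gamma_A+N$ and $\gamma_B+N$, and they are simple.

Pull the cross-sections back to the hemisphere by the shear followed by radial projection. As $\eta\to0$, the coefficients of the resulting forms and their $(\alpha,\epsilon)$-derivatives converge boundedly almost everywhere. So the eigenvalues converge, and simple eigenfunctions converge in $H^1$. By (6.4), for fixed $k,l,m,N$, the least exponents remain simple and converge in $C^1$ as functions of $(\alpha,\epsilon)$.

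At $\epsilon=0$, the *state* $(l,N)$ is the ground state with angular factor $\cos l\phi\,\cos(N\arg w)$. Its *level* is $\gamma_l(\alpha)+N$. To continue it within class $A$, choose the eigenfunction satisfying $\varphi(-\phi)=\overline{\varphi(\phi)}$ and take its real part.

**One move.** Let $\Delta=k^{-1/2}$. Suppose that, at $\alpha=\alpha_0$,
$$\Delta\le(\gamma_m+N')-(\gamma_l+N)\le5\Delta .$$
We claim that, for all small $\eta>0$, either of the states $(l,N)$, $(m,N')$ at $\alpha_0$ can be joined by admissible arcs to a multiple of the other at $\alpha_0-5\epsilon_0$.

Consider $\mathsf d=(\gamma_B+N')-(\gamma_A+N)$ at $\alpha_1=\alpha_0-2\epsilon_0$. By (6.3),
$$\mathsf d(\alpha_1,0)\ge\Delta-Ck^{-11/10}>0,\qquad\mathsf d(\alpha_1,\epsilon_0)\le6\Delta-ck^{-13/30}<0 .$$
So $\mathsf d(\alpha_1,\epsilon_1)=0$ for some $\epsilon_1\in(0,\epsilon_0)$. The zero curve through this point has slope $|d\epsilon/d\alpha|\le Ck^{-2/3}$. By $C^1$ convergence, the same holds for the actual exponents when $\eta$ is small.

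Go straight from $(\alpha_0,0)$ to $(\alpha_1,\epsilon_1)$. Follow the zero curve for a short time, while interpolating linearly from one eigenfunction to the other. They are linearly independent, since their symmetry types differ. Then go straight to $(\alpha_0-5\epsilon_0,0)$. All three arcs are admissible, which proves the claim.

**The schedule.** We use stages $k=k_0,2k_0,4k_0,\dots$, with $k_0$ large. Stage $k$ begins with $\alpha=\sqrt3+\Delta$, $\epsilon=0$, and a state $(l,N)$ with $l\in[k/40,k/10]$ and level at least $k$.

As long as $\alpha-\sqrt3\in[\frac34\Delta,\Delta]$, formula (6.2) gives
$$\tfrac12\Delta\le\gamma_{l+1}-\gamma_l-2\le\Delta .$$
Consequently, as $l$ ranges over either $[k/20,k/10]$ or $(k/10,k/5]$, the numbers $\gamma_l$ modulo $1$ meet every closed interval of length $\Delta$. These $\gamma_l$ are less than $k/2$. So the levels $\gamma_l+N$, $N\ge0$, from either range meet every such interval above $k/2$.

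We can therefore make two moves:

1. Go up, by an amount in $[4\Delta,5\Delta]$, to a state with $m\in(k/10,k/5]$.
2. Go down, by an amount in $[\Delta,2\Delta]$, to a state with $l\in[k/20,k/10]$.

The change of $\alpha$ shifts levels by only $O(k^{-11/10})$, so the pair of moves raises the level by at least $\Delta$. After $O(k^{3/2})$ pairs the level is at least $3k$. Meanwhile $\alpha$ has decreased by
$$O(k^{3/2}\epsilon_0)=O(k^{-3/5})=o(\Delta),$$
so it has stayed in the required range.

To finish the stage, decrease $\alpha$ to $\sqrt3+(2k)^{-1/2}$ with $\epsilon=0$. By (6.3) the level changes by $O(k^{1/2})$, so it remains at least $2k$. Also $l\in[2k/40,2k/10]$. These are the starting conditions of stage $2k$.

Each stage has finitely many moves, and they were chosen using only the levels at $\eta=0$. Choose a decreasing sequence $\eta_k>0$ such that, for $0<\eta\le\eta_k$, all moves of stage $k$ are possible and the actual exponents are within $1$ of their values at $\eta=0$. Perform stage $k$ with $\eta=\eta_k$, and decrease $\eta$ to $\eta_{2k}$ during its last arc.

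The exponents in stage $k$ are at least $k-2$. We have obtained a climbing path satisfying (b), and Proposition 5.1 completes the proof of Theorem 4. ∎
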